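\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Der}{Der}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A sharp Kakeya estimate under the Wolff axioms\\ over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of lines in $\F_q^n$ obeys the Wolff axioms if every $k$-plane contains $O(q^{k-1})$ of its members. Wolff proved that $q^{n-1}$ such lines cover $\gtrsim q^{(n+2)/2}$ points. Tao showed that this is sharp for $n=4$ and raised the question of what happens in higher dimensions. This paper determines the optimal exponent over prime fields in every dimension: it is $\lceil(2n+1)/3\rceil$. Over an arbitrary finite field, a planebrush argument gives the exponent $(2-\sqrt2)(n-4)+3$, so Wolff's exponent is never optimal for $n\geq5$. The planebrush also shows that a family $\T$ of tubes in $\R^n$ obeying the convex Wolff axioms has multiplicity at most about $(\#\T)^{\sqrt2-1}$, which improves Wolff's volume bound for $n\geq7$.
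\end{abstract}

\section{Introduction}

\subsection{Background}
Lines pointing in distinct directions cannot crowd into a plane. Wolff~\cite{Wolff95,Wolff99} isolated this property, now called the \emph{Wolff axioms}, and showed that it forces a Kakeya set to have dimension at least $(n+2)/2$. The problem considered here is to find the best exponent that follows from these axioms alone.

Over finite fields, the answer has been known only in low dimensions. For $n=3$, Mockenhaupt and Tao~\cite{MT} observed that $5/2$ is optimal over fields of square order. Ellenberg and Hablicsek~\cite{EH}, extending work of Guth and Katz~\cite{GK}, proved that the exponent is $3$ over prime fields. For $n=4$, Tao~\cite{Tao} showed that the lines on a quadric attain Wolff's exponent $3$. He proposed extending these examples to higher dimensions, and remarked that $(n+2)/2$ might not be sharp for large $n$. Over fields of square order, Georgiev~\cite{Georgiev} constructed families covering $O(q^{0.8n})$ points, with the axioms verified up to a heuristically negligible set of lines. To our knowledge, Wolff's has remained the best lower bound for $n\geq5$.

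The situation in $\R^n$ is similar. Wang and Zahl~\cite{WZ} proved that tubes in $\R^3$ obeying the convex Wolff axioms are essentially disjoint. Quadrics show that this fails for $n\geq4$; see~\cite[Section~4]{ZahlSurvey}. The stronger estimates known in high dimensions use more than the axioms. Those of Katz and Tao~\cite{KT} use separated directions, and those of~\cite{HRZ,Zahl21} use non-concentration near algebraic varieties. Dvir's theorem~\cite{Dvir} and the recently announced resolution of the Euclidean Kakeya conjecture~\cite{OpenAI} also concern separated directions, and neither is used below.

The starting point of this paper is the work of Kulkarni~\cite{Kulkarni} on sticky Kakeya sets, which extends the planebrush of Katz and Zahl~\cite{KZ} (see also~\cite{LRZ}) to high dimensions. Kulkarni divides families of tubes into \emph{broad} and \emph{plany} ones. A broad family is controlled by a multilinear estimate. In a plany family, the tubes through a point lie in a plane $V$. The tubes meeting them can then be sorted into planes containing $V$, and a lower-dimensional estimate applies in each. Here this scheme is carried out under the Wolff axioms alone.

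\subsection{Notation}
The notation $X\lesssim Y$ means $X\leq CY$, where $C$ depends only on $n$ unless stated otherwise. A \emph{$k$-plane} is an affine subspace of dimension $k$. A \emph{$\delta$-tube} $T$ is the $\delta$-neighborhood of a unit segment, and $v_T$ is a unit vector along it. A \emph{shading} assigns to each line or tube $T$ a (measurable) subset $Y(T)$, and $E$ denotes the union of these subsets. The union of a shading $Y'$ is written $E'$. All families are finite and nonempty.

\begin{definition}[Wolff axioms]
A family $L$ of lines in $\F_q^n$ obeys the \emph{Wolff axioms with constant $A$} if every $k$-plane, $1\leq k\leq n$, contains at most $Aq^{k-1}$ lines of $L$. A family $\T$ of $\delta$-tubes in $\R^n$ obeys the \emph{convex Wolff axioms with constant $A$} if every convex set $W$ contains at most $A|W|\delta^{1-n}$ tubes of $\T$.
\end{definition}

\subsection{Main results}
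The first two results come directly from the planebrush.

\begin{theorem}\label{thm-fq}
Let $n\geq4$, $A\geq1$ and $0<\lambda\leq1$, and put $d_0=(2-\sqrt2)(n-4)+3$. There is $c=c(n,A,\lambda)>0$ such that, for every prime power $q$, if $L$ obeys the Wolff axioms in $\F_q^n$ with constant $A$ and $\#Y(\ell)\geq\lambda q$ for all $\ell\in L$, then
\[\#E\geq c\,q^{d_0-n+1}\,\#L.\]
\end{theorem}

Note that $d_0>(n+2)/2$ for every $n\geq5$. The number $d_0$ is the Hausdorff dimension bound that Katz and Tao~\cite{KT} obtained for Besicovitch sets by arithmetic methods.

\begin{theorem}\label{thm-rn}
For every $n\geq2$ and $\varepsilon>0$ there are $\eta,\delta_0>0$ with the following property. Let $\delta\leq\delta_0$, and let $\T$ be a family of $\delta$-tubes in the unit ball of $\R^n$ obeying the convex Wolff axioms with constant $\delta^{-\eta}$. If $|Y(T)|\geq\delta^\eta|T|$ for all $T\in\T$, then
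\[|E|\geq\delta^{\varepsilon}\,(\#\T)^{-(\sqrt2-1)}\sum_{T\in\T}|T|.\]
\end{theorem}

For $\#\T\sim\delta^{1-n}$ this is a bound at dimension $(2-\sqrt2)(n-1)+1$, which exceeds $(n+2)/2$ when $n\geq7$. No stickiness is assumed.

The main result solves the problem over prime fields.

\begin{theorem}\label{thm-main}
Let $n\geq2$ and $d=\lceil(2n+1)/3\rceil$.
\begin{enumerate}[(a)]
\item Let $p$ be prime and $0<\lambda\leq 1$. If $L$ obeys the Wolff axioms in $\F_p^n$ with constant $A$ and $\#Y(\ell)\geq\lambda p$ for all $\ell\in L$, then
\[\#E\gtrsim A^{-1}\lambda^{d}\,p^{d-n+1}\,\#L.\]
\item For every prime power $q$, there are $q^{n-1}$ lines in $\F_q^n$ that obey the Wolff axioms with constant $4^{n-d}$ and cover at most $q^d$ points.
\end{enumerate}
\end{theorem}

Thus the smallest union of $p^{n-1}$ lines obeying the Wolff axioms has order $p^d$. For $n=3,4,5,6,7$ the exponent is $3,3,4,5,5$. The power $\lambda^d$ makes (a) a restricted weak-type maximal estimate at dimension $d$. Primality cannot be dropped from (a), by the example in~\cite{MT}. The optimal exponents for general $q$ and for $\R^n$ are not determined here.

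To prove (a), the lines are first confined to varieties of bounded degree. The plany/broad dichotomy is then applied to the tangent planes of such a variety \emph{along a line}. If they span a large space, the variety contains few lines. If they span a small one, the lines can be sorted into few planes, and the Wolff axioms apply in each.

\subsection{Outline}
Section~\ref{sec-brush} proves Theorems~\ref{thm-fq} and~\ref{thm-rn}. Section~\ref{sec-prime}, which can be read independently, proves Theorem~\ref{thm-main}(a). Section~\ref{sec-example} proves Theorem~\ref{thm-main}(b).

\section{Planebrush estimates under the Wolff axioms}\label{sec-brush}

\subsection{A refinement}
\begin{lemma}\label{lem-refine}
Let $Y(T)$, $T\in\T$, be sets of measure at least $m>0$ whose union $E$ has finite measure, and let $\mu=m\,\#\T/|E|$. There are a nonempty $\T'\subseteq\T$ and sets $Y'(T)\subseteq Y(T)$, $T\in\T'$, of measure at least $m/4$, such that each point of $E'$ lies in at least $\mu/4$ of the sets $Y'(T)$.
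\end{lemma}
\begin{proof}
The sets $Y(T)$ cut $E$ into finitely many cells. Repeatedly discard a cell lying in fewer than $\mu/4$ of the remaining sets, or a set whose remaining measure is less than $m/4$. This reduces $\sum|Y(T)|$ by at most $\mu|E|/4+m\,\#\T/4=m\,\#\T/2$ in total, so something remains.
\end{proof}

\subsection{The planebrush over a finite field}
\begin{proof}[Proof of Theorem~\ref{thm-fq}]
Constants in this proof may depend on $n$, $A$ and $\lambda$, and $q$ may be assumed large. Put $\gamma=\sqrt2-1$ and $b(n)=1+\gamma\max(n-4,0)$. We show by induction, for all $n\geq1$, that
\[\mu:=q\,\#L/\#E\lesssim q^{b(n)}.\]
For $n\geq4$ this is the theorem. For $n\leq3$, take $\min(\#L,\lceil\lambda q/2\rceil)$ of the lines. Each has at least $\lambda q/2$ shaded points lying on none of the others, so $\#E\gtrsim q\min(\#L,q)\gtrsim\#L$, as required.

Let $n\geq4$, and let $(L',Y')$ be given by Lemma~\ref{lem-refine}. For $x\in E'$, let $V(x)$ be the plane spanned by the lines whose shading $Y'$ contains $x$. Let $k$ be the least dimension of these planes. The joints argument of~\cite{KSS,Quilodran} gives
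\begin{equation}\label{eq-joints}
\#E\gtrsim q^k.
\end{equation}
Indeed, a generic linear map $\pi$ to $\overline{\F}_q^{\,k}$ is injective on $E'$ and maps each $V(x)$ onto the target. If \eqref{eq-joints} fails, some nonzero polynomial of degree less than $\lambda q/4$ vanishes on $\pi(E')$. Take one of least degree. It vanishes on the image of every line of $L'$, so its gradient vanishes on $\pi(E')$. By minimality its partial derivatives are zero. It is therefore a $p$-th power, where $p$ is the characteristic, and this contradicts minimality.

\emph{Broad case: $k\geq n-b(n)$.} Since $\#L\lesssim q^{n-1}$, the claim follows from \eqref{eq-joints}.

\emph{Plany case: $k<n-b(n)$.} Then $k+1<n$. Fix $x$ such that $V=V(x)$ has dimension $k$. The shadings through $x$ cover $\gtrsim\mu q$ points of $V$, so there are $\gtrsim\mu^2q$ pairs $(y,\ell)$ with $\ell\in L'$ and $y\in V\cap Y'(\ell)$. If half of these pairs have $\ell\subseteq V$, the Wolff axioms and \eqref{eq-joints} give $\mu^2\lesssim q^{k-1}\lesssim\#L/\mu$. Then $\mu\lesssim q^{(n-1)/3}\leq q^{b(n)}$.

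Otherwise $\gtrsim\mu^2q$ lines meet $V$ in exactly one point. Each lies in a unique $(k+1)$-plane containing $V$, and these planes are disjoint outside $V$. Apply the inductive hypothesis in each of them, with the shading $Y'(\ell)\setminus V$. Summing gives $\#E\gtrsim q^{2-b(k+1)}\mu^2$, so
\[\mu^3\lesssim q^{n-2+b(k+1)}.\]
Since $k-3<(1-\gamma)(n-4)$ and $1+\gamma-\gamma^2=3\gamma$,
\[n-2+b(k+1)\leq3+(n-4)\big(1+\gamma(1-\gamma)\big)=3b(n).\qedhere\]
\end{proof}

\subsection{The planebrush with a convex base}
Tubes in $\R^n$ can be neither plany nor broad. In~\cite{Kulkarni}, stickiness is used to exclude the intermediate cases. Here the plane $V(x)$ is instead replaced by a convex body. The input is the endpoint multilinear Kakeya inequality of Guth~\cite{Guth}, in the form given by Carbery and Valdimarsson~\cite[Theorem~1]{CV}: for any family $\mathbb{S}$ of $\delta$-neighborhoods of lines in $\R^n$, repetitions allowed,
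\begin{equation}\label{eq-mk}
\int\Big(\sum_{S_1,\ldots,S_n\in\mathbb{S}}\chi_{S_1}\cdots\chi_{S_n}\,|v_{S_1}\wedge\cdots\wedge v_{S_n}|\Big)^{\frac1{n-1}}\lesssim\big(\delta^{n-1}\#\mathbb{S}\big)^{\frac n{n-1}}.
\end{equation}
The next lemma is a variant of the planiness estimate in~\cite{Guth}.

\begin{lemma}[Base of the planebrush]\label{lem-base}
Let $\T$ be a family of $\delta$-tubes, $\delta\leq1/2$, with $|Y(T)|\geq\lambda|T|$ for all $T$. There are a point $x\in E$ and a symmetric convex body $V$, with $B(0,\delta)\subseteq V\subseteq B(0,C_n)$ and $|V|\lesssim\lambda^{-n}|E|$, such that $v_T\in V$ for at least half of the tubes with $x\in Y(T)$.
\end{lemma}
\begin{proof}
For $x\in E$, choose $T$ uniformly among the $\mu(x)$ tubes with $x\in Y(T)$. Then choose $u$ uniformly among the $2n$ vectors $v_T\pm\delta e_i$. Let $Z(x)$ be the zonotope with support function $h(\xi)=\mathbb{E}|\xi\cdot u|$. Its volume is $\frac{2^n}{n!}\mathbb{E}|u_1\wedge\cdots\wedge u_n|$, where the $u_i$ are independent copies of $u$.

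Each $T$ lies in the $2\delta$-neighborhood of a line in each of the directions $v_T\pm\delta e_i$. So \eqref{eq-mk} gives
\[\int_E\mu(x)^{\frac n{n-1}}|Z(x)|^{\frac1{n-1}}\,dx\lesssim\big(\delta^{n-1}\#\T\big)^{\frac n{n-1}}.\]
By H\"older's inequality, $\int\mu^{n/(n-1)}\gtrsim(\lambda\delta^{n-1}\#\T)^{n/(n-1)}|E|^{-1/(n-1)}$. Hence $|Z(x)|\lesssim\lambda^{-n}|E|$ for some $x$.

Since $|s+t|+|s-t|\geq2\max(|s|,|t|)$, we have $h(\xi)\geq\delta|\xi|/n$ and $h(\xi)\geq\mathbb{E}|\xi\cdot v_T|$. By John's theorem there are linear coordinates in which $B(0,1)\subseteq Z(x)\subseteq B(0,\sqrt n)$, and in these coordinates $\mathbb{E}|v_T|\leq n^{3/2}$. By Markov's inequality, $V=2n^{3/2}Z(x)$ has the required properties.
\end{proof}

Following the formulation in~\cite{GWZ}, let $\cK(\beta)$ be the statement of Theorem~\ref{thm-rn} with $\beta$ in place of $\sqrt2-1$.

\begin{proposition}\label{prop-iterate}
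If $0<\beta\leq1$, then $\cK(\beta)$ implies $\cK\big(\frac{1+\beta}{3+\beta}\big)$.
\end{proposition}
\begin{proof}
Fix $\varepsilon>0$. Take $\eta>0$ so small that $\cK(\beta)$ holds with the parameters $\varepsilon$ and $2\eta$. Write $X\preceq Y$ if $X\lesssim\delta^{-C\eta}Y$ with $C=C(n)$. Let $(\T,Y)$ satisfy the hypotheses of Theorem~\ref{thm-rn}, with $\delta$ small, and put
\[M=\delta^{1-n}|E|,\qquad\mu=\#\T/M,\qquad r=c\,\delta^\eta,\]
where $c=c(n)$ is small. Let $(\T',Y')$ be given by Lemma~\ref{lem-refine}. Each point of $E'$ lies in $\succeq\mu$ of its shadings. Apply Lemma~\ref{lem-base} to $(\T',Y')$, and place the origin at the resulting point. Then $|V|\preceq|E|$.

Let $\|\cdot\|$ be the norm with unit ball $V$, so that $1\lesssim\|v_T\|\leq\delta^{-1}$. For $s\geq1$, the points of the axis of $T$ within $\delta$ of $sV$ lie in $2sV$. Therefore
\begin{equation}\label{eq-cross}
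|T\cap sV|\lesssim s\,\delta^{n-1}/\|v_T\|.
\end{equation}

\emph{Step 1: the number of tubes in the planebrush.} There are $\succeq\mu$ tubes with $0\in Y'(T)$ and $v_T\in V$. Their shadings lie in $3V$; let $B$ be their union. At least half of each shading lies outside $B(0,r)$. If $|z|\geq r$, the tubes containing both $0$ and $z$ lie in a convex set of volume $\lesssim(\delta/r)^{n-1}$, so there are $\preceq1$ of them. Thus $|B|\succeq\mu\delta^{n-1}$, and
\[\sum_{T\in\T'}|T\cap3V|\geq\sum_{T\in\T'}|Y'(T)\cap B|\succeq\mu^2\delta^{n-1}.\]
By \eqref{eq-cross} and dyadic pigeonholing, there is $\theta\gtrsim1$ such that
\[\T_\theta:=\{T\in\T':T\cap3V\neq\emptyset,\ \theta\leq\|v_T\|<2\theta\}\qquad\text{satisfies}\qquad\#\T_\theta\succeq\theta\mu^2.\]

\emph{Step 2: sorting the tubes.} Let $\{w_j\}$ be a maximal subset of $\{w:\|w\|=\theta\}$ that is $1$-separated in the norm $\|\cdot\|$. Put $W_j=[-2,2]w_j+7V$. Assign each $T\in\T_\theta$ to an index $j$ for which $w_j$ is within distance $1$ of $\theta v_T/\|v_T\|$. Then $T\subseteq W_j$. Let $\T_j$ be the set of tubes assigned to $j$. Since $|W_j|\lesssim\theta|V|$, the convex Wolff axioms give $\#\T_j\preceq\theta M$.

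If $\theta\leq14/r$, there are $\preceq1$ indices $j$, and we put $Y''=Y'$. Otherwise put $Y''(T)=Y'(T)\setminus r\theta V$. By \eqref{eq-cross}, this retains half of each shading. If $z\in W_j$ and $\|z\|\geq r\theta>14$, then $w_j$ is within distance $14/r$ of $\pm\theta z/\|z\|$, which holds for $\lesssim r^{-n}$ indices. In both cases, each point lies in $\preceq1$ of the sets $\bigcup_{T\in\T_j}Y''(T)$.

\emph{Step 3: the volume of the planebrush.} Apply $\cK(\beta)$ to each nonempty $(\T_j,Y'')$ and sum over $j$. This gives
\[M\succeq\delta^\varepsilon(\theta M)^{-\beta}\,\#\T_\theta\succeq\delta^\varepsilon M^{-\beta}\mu^2.\]
Hence $M\succeq\delta^{\varepsilon/3}(\#\T)^{2/(3+\beta)}$. Since $\frac2{3+\beta}=1-\frac{1+\beta}{3+\beta}$, the proposition follows by taking $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rn}]
The statement $\cK(1)$ is trivial. The iterates of $1$ under $\beta\mapsto(1+\beta)/(3+\beta)$ decrease to $\sqrt2-1$. Since $\#\T\lesssim\delta^{-n}$, the remaining error in the exponent can be absorbed into $\delta^\varepsilon$.
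\end{proof}

\section{The sharp estimate over prime fields}\label{sec-prime}

Subsections~\ref{sub-sort} and~\ref{sub-brush} prove two lemmas about fields of characteristic zero. Subsection~\ref{sub-generic} attaches such fields to a sequence of counterexamples, and Subsection~\ref{sub-proof} reaches a contradiction. Two standard facts are used throughout. In characteristic zero, a derivation extends to every field extension, uniquely if the extension is algebraic. Also, if $K/F$ is finitely generated, the space $\Der(K/F)$ of derivations of $K$ vanishing on $F$ has dimension $\trdeg(K/F)$.

\subsection{Sorting the lines of a variety into planes}\label{sub-sort}
The first lemma concerns the generic line $\{(t,a+tb)\}$ of a family sweeping out a variety of dimension at most $r+1$. It says that the family is covered by a $z$-parameter family of $(u+1)$-planes with $z+u\leq3r/2$. Families of nearly maximal dimension were classified by Segre and Rogora; see~\cite{Rogora}. The broad half of the proof is a linearized form of Bourgain's three slices~\cite{Bourgain}. The plany half adapts the classical proof of biduality~\cite{Kleiman}.

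\begin{lemma}[Plany or broad]\label{lem-sort}
Let $F$ have characteristic zero and let $K=F(a,b)$, where $a,b\in K^N$. Suppose that $\trdeg(F(a+tb)/F)\leq r$ for $t=0,1,2$. Then there are a field $F\subseteq F'\subseteq K$ and a subspace $U\subseteq(F')^N$ such that
\begin{equation}\label{eq-contain}
a,b\in(F')^N+KU
\end{equation}
and $\trdeg(F'/F)+\dim U\leq3r/2$. Here $KU$ is the $K$-span of $U$.
\end{lemma}
\begin{proof}
For an intermediate field $F'$, let $S(F')\subseteq K^N$ be the $K$-span of the vectors $\Theta a$ and $\Theta b$, $\Theta\in\Der(K/F')$. Put $s=\dim S(F)$. Geometrically, $S(F)$ is spanned by the tangent planes along the line.

\emph{Broad case: $s\geq3r/2$.} For $t=0,1,2$, the space $X_t=\{\Theta(a+tb):\Theta\in\Der(K/F)\}$ has dimension at most $r$. The map
\[X_0\oplus X_1\oplus X_2\to K^N,\qquad(y_0,y_1,y_2)\mapsto y_0-2y_1+y_2,\]
has image $S(F)$. Its kernel contains a copy of $\Der(K/F)$, embedded by $\Theta\mapsto(\Theta(a+tb))_{t=0,1,2}$. Therefore $\trdeg(K/F)\leq3r-s\leq3r/2$, and we can take $F'=K$ and $U=0$.

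\emph{Plany case: $s<3r/2$.} Call $(F',U)$ \emph{admissible} if \eqref{eq-contain} holds and
\[\trdeg(F'/F)+\dim S(F')\leq s.\]
The pair $(F,F^N)$ is admissible. Choose an admissible pair with $\dim U$ minimal. By \eqref{eq-contain}, $S:=S(F')$ is contained in $KU$. It suffices to show that $S=KU$.

Suppose not. Subtracting vectors in $(F')^N$ from $a$ and $b$ and using coordinates on $U$, we may assume that $U=(F')^N$, with a new value of $N$. The annihilator $S^\perp$ has dimension $j\geq1$. After reordering, it projects isomorphically onto the first $j$ coordinates. Let $\xi\in S^\perp$ be the vector whose first $j$ coordinates are $(1,0,\ldots,0)$. Put
\[\alpha=\xi\cdot a,\qquad\beta=\xi\cdot b,\qquad F''=F'(\xi,\alpha,\beta),\qquad z=\trdeg(F''/F').\]
Because $\xi$ annihilates $S$,
\begin{equation}\label{eq-dual}
\Theta\alpha=(\Theta\xi)\cdot a,\qquad\Theta\beta=(\Theta\xi)\cdot b\qquad\text{for all }\Theta\in\Der(K/F').
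\end{equation}
Let $\Theta_1,\ldots,\Theta_z\in\Der(F''/F')$ be dual to a transcendence basis, and extend them to $K$. Put $\xi_i=\Theta_i\xi\in(F'')^N$.

The $\xi_i$ are linearly independent over $K$. Indeed, if $\sum c_i\xi_i=0$, then $\sum c_i\Theta_i$ kills $\xi$. By \eqref{eq-dual} it kills $F''$, so all $c_i$ vanish. Moreover, the first $j$ coordinates of each $\xi_i$ are zero. Hence the $\xi_i$ are independent modulo $S^\perp$.

Let $U''\subsetneq(F'')^N$ be the annihilator of $\xi,\xi_1,\ldots,\xi_z$. By \eqref{eq-dual}, the products of $a$ and $b$ with these vectors lie in $F''$. So \eqref{eq-contain} holds for $(F'',U'')$. Also $S(F'')\subseteq S\cap KU''$, and this intersection has dimension $\dim S-z$. Thus $(F'',U'')$ is admissible, contradicting minimality.
\end{proof}

\subsection{Iterated brushes}\label{sub-brush}
The second lemma will produce varieties of bounded degree. Think of $x$ as a generic point of a variety of dimension $r$ and uncontrolled degree, and of $D$ as differentiation along a line through $x$. The ideal $I_s$ below describes the brush reached from $x$ by chains of $s$ lines. The count of jets follows the idea used to bound the degree of Fano varieties in~\cite{Campana,KMM}.

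\begin{lemma}\label{lem-brush}
Let $K\subseteq K'$ be fields of characteristic zero, with $K$ algebraically closed in $K'$. Let $D_1,\ldots,D_r$ be commuting derivations of $K$. Let $D$ be a derivation of $K'$ whose restriction to $K$ is a $K'$-linear combination of the $D_i$, and put $K_0=\{c\in K:Dc=0\}$. If $x\in K^n$ and $D^2x=0$, then $\trdeg(K_0(x)/K_0)\leq r$.
\end{lemma}
\begin{proof}
\emph{Step 1: the brushes stabilize.} Let $X=(X_1,\ldots,X_n)$ be indeterminates, and let $D$ act on the coefficients of polynomials in $K'[X]$. Define
\[I_0=\{g\in K[X]:g(x)=0\},\qquad I_{s+1}=\{g\in K[X]:D^ag\in I_sK'[X]\text{ for all }a\geq0\}.\]
Taking $a=0$ shows that $I_{s+1}\subseteq I_s$. If $I_s$ is prime, then $B=K'[X]/I_sK'[X]$ is a domain, because $K'/K$ is a regular extension. Now $I_{s+1}$ is the kernel of the ring homomorphism
\[K[X]\to B[[t]],\qquad g\mapsto\sum_{a\geq0}\frac{t^a}{a!}D^ag,\]
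so it is prime as well. A chain of primes in $K[X]$ has length at most $n$. Therefore $I:=I_n$ equals $I_{n+1}$, and $DI\subseteq IK'[X]$.

\emph{Step 2: differentiating along a line costs little.} Let $\mathfrak{g}$ be the set of derivations of $K'$ whose restriction to $K$ is a $K'$-linear combination of the $D_i$. It contains $D$ and an extension of each $D_i$. It is closed under commutators, because the $D_i$ commute.

Fix $M\geq1$, and let $m=(x^\alpha)_{|\alpha|\leq M}$. Let $O_j$ be the $K'$-span of the vectors $\Theta_1\cdots\Theta_i\,m$ with $0\leq i\leq j$ and $\Theta_1,\ldots,\Theta_i\in\mathfrak{g}$. By induction on $j$, it is spanned by the vectors $D_1^{\gamma_1}\cdots D_r^{\gamma_r}m$ with $|\gamma|\leq j$. So $O_j$ has a basis with entries in $K$, and $\dim O_j\leq\binom{j+r}{r}$. We claim that
\begin{equation}\label{eq-jets}
D^aO_j\subseteq O_{j+M}\qquad\text{for all }a\geq0.
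\end{equation}
Moving each $D$ to the right expresses $D^a\Theta_1\cdots\Theta_i\,m$ as a sum of terms $\Theta_1'\cdots\Theta_i'D^em$. Here each $\Theta'_l$ is an iterated commutator of $\Theta_l$ with $D$, and so lies in $\mathfrak{g}$. Since $D^2x=0$, the terms with $e>M$ vanish. The others lie in $O_{i+M}$, and \eqref{eq-jets} follows by the Leibniz rule.

\emph{Step 3: the brushes are small.} Identify a polynomial $g$ of degree at most $M$ with its vector of coefficients, so that $g(x)=\langle g,m\rangle$. We show by induction on $s$ that if $g\in K'[X]$ has degree at most $M$ and annihilates $O_{sM}$, then $g\in I_sK'[X]$. Since $O_{sM}$ has a basis over $K$, it suffices to consider $g\in K[X]$. The case $s=0$ is clear. If $g$ annihilates $O_{(s+1)M}$ and $y\in O_{sM}$, then \eqref{eq-jets} gives
\[\langle D^ag,y\rangle=\sum_{b=0}^a(-1)^b\binom abD^{a-b}\langle g,D^by\rangle=0.\]
Thus $D^ag\in I_sK'[X]$ for all $a$, which means that $g\in I_{s+1}$.

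It follows that $I_{\leq M}$, the part of $I$ of degree at most $M$, has codimension at most $\binom{nM+r}{r}$ in $K[X]_{\leq M}$. Take its basis in reduced row echelon form. For a basis vector $g$, Step 1 shows that $Dg$ lies in the $K'$-span of the basis. It also vanishes in all pivot positions, so $Dg=0$. Hence the basis lies in $K_0[X]$, and it vanishes at $x$. The monomials $x^\alpha$ with $|\alpha|\leq M$ therefore span a space of dimension $O(M^r)$ over $K_0$. Letting $M\to\infty$ proves the lemma.
\end{proof}

\subsection{Generic flags}\label{sub-generic}
A \emph{configuration} consists of a prime $p$, a family $L$ obeying the Wolff axioms in $\F_p^n$ with a constant $A$, and a shading with $\#Y(\ell)=R\geq1$ for all $\ell$. Each line is given a direction vector $v_\ell\neq0$. A \emph{flag} is a pair $(y,\ell)$ with $y\in Y(\ell)$. Put
\[\rho=\frac{A\,\#E}{R^d\,p^{1-n}\,\#L}.\]
Theorem~\ref{thm-main}(a) asserts that $\rho\gtrsim1$. Call a sequence of configurations, indexed by $\nu$, \emph{bad} if $\rho\to0$. The index $\nu$ is usually suppressed, and in the rest of this section implicit constants may depend on the sequence. Since $\#L\leq Ap^{n-1}$, we have $\rho\geq R^{-d}$. So $R\to\infty$ and $p\to\infty$ along a bad sequence.

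Two operations turn a bad sequence into another one.
\begin{enumerate}
\item[(R)] \emph{Restriction.} Suppose that a set $S$ contains a proportion at least $c>0$ of the flags for infinitely many $\nu$. For those $\nu$, at least $c\,\#L/2$ lines have at least $cR/2$ flags in $S$. Keep these lines, and $\lceil cR/2\rceil$ such flags on each. This gives a bad sequence with all flags in $S$.
\item[(P)] \emph{Partition.} Suppose that each $L$ is divided into classes, and that each point lies in shadings from at most $C$ classes, with $C$ independent of $\nu$. Then some class has ratio at most $C\rho$. These classes form a bad sequence.
\end{enumerate}

The following use of ultraproducts is in the spirit of~\cite{Hrushovski}. Let $\Omega_\nu$ be the set of flags of the $\nu$-th configuration of a bad sequence. Choose an ultrafilter $\cU$ on $\bigsqcup_\nu\Omega_\nu$ containing every set whose density in $\Omega_\nu$ tends to $1$. Then (R) applies to every $S\in\cU$.

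Let $\K$ consist of the functions on $\bigsqcup_\nu\Omega_\nu$ that map each $\Omega_\nu$ to $\F_{p_\nu}$, two functions being identified if they agree on a member of $\cU$. This is a field of characteristic zero. The functions depending only on $\nu$ form a subfield $F$. The functions $(y,\ell)\mapsto y$ and $(y,\ell)\mapsto v_\ell$ define vectors $x,v\in\K^n$ with $v\neq0$. We call $(x,v)$ a \emph{generic flag}, and $\trdeg(F(x)/F)$ its \emph{dimension}. Any finite list of equations and inequations valid in $\K$ holds on a member of $\cU$.

Let $\cA$ be the ring of sequences of polynomials $P_\nu\in\F_{p_\nu}[X_1,\ldots,X_n]$ with $\deg P_\nu=o(R_\nu)$. Every $P\in\cA$ has a value $P(x)\in\K$, and every polynomial over $F$ is represented in $\cA$. Let $K_1\subseteq\K$ be the field generated by these values, and let $K'=K_1(v)$. Below, $\nabla$ is the gradient in the variables $X$.

\begin{lemma}\label{lem-flow}
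For $Q\in\cA[X'_1,\ldots,X'_n]$, the rule $D\big(Q(x,v)\big)=v\cdot\nabla Q(x,v)$ defines a derivation $D$ of $K'$. It satisfies $DF=0$, $Dx=v$ and $Dv=0$.
\end{lemma}
\begin{proof}
It suffices to show that $Q(x,v)=0$ implies $v\cdot\nabla Q(x,v)=0$. Consider the flags at which $Q$ vanishes and $v\cdot\nabla Q$ does not. On a line carrying such a flag, $Q(\cdot,v_\ell)$ restricts to a nonzero polynomial of degree $o(R)$. So each line carries $o(R)$ such flags, and the set of them is not in $\cU$.
\end{proof}

In particular, $x$ is not algebraic over $F$, so every generic flag has dimension at least $1$.

\begin{proposition}[Counting lines]\label{prop-count}
If a bad sequence has a generic flag of dimension at most $k$, then $\#L\lesssim Ap^{\lfloor3(k-1)/2\rfloor}$ for infinitely many $\nu$.
\end{proposition}
\begin{proof}
Reorder the coordinates so that $v_1\neq0$, and write the line $x+\K v$ as $\{(t,a+tb)\}$ with $a,b\in\K^{n-1}$. If a polynomial over $F$ vanishes at $x$, applying $D$ repeatedly shows that it vanishes on this line. For $t=0,1,2$, the point $(t,a+tb)$ also satisfies the equation $X_1=t$. The point $x$ does not, since $Dx_1\neq0$. Hence $\trdeg(F(a+tb)/F)\leq k-1$.

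Let $F'$ and $U$ be given by Lemma~\ref{lem-sort}, and put $z=\trdeg(F'/F)$ and $u=\dim U$. Choose $a_0,b_0\in(F')^{n-1}$ with $a-a_0$ and $b-b_0$ in $\K U$. Let $c$ be the tuple formed by $a_0$, $b_0$ and a basis of $U$. All entries of $c$ are algebraic over the field generated over $F$ by at most $z$ of them.

Consequently there is $S\in\cU$ with two properties. First, $c$ takes $O(p^z)$ values on each $S\cap\Omega_\nu$. Second, the line of each flag in $S$ lies in a plane of dimension at most $u+1$ determined by the value of $c$. By the Wolff axioms, $O(Ap^{z+u})$ lines have a flag in $S$. These lines make up a proportion of $L$ that is bounded below for infinitely many $\nu$. Finally, $z+u$ is an integer not exceeding $3(k-1)/2$.
\end{proof}

\subsection{Proof of the sharp estimate}\label{sub-proof}
\begin{proof}[Proof of Theorem~\ref{thm-main}(a)]
Suppose that a bad sequence exists. Among all bad sequences and all their generic flags, choose one of least dimension $k$. Reorder the coordinates so that $x_1,\ldots,x_k$ is a transcendence basis of $F(x)/F$. For $i>k$ there are $G_i\in F[X_1,\ldots,X_k,X_i]$ with
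\begin{equation}\label{eq-variety}
G_i(x)=0,\qquad\partial_iG_i(x)\neq0.
\end{equation}
By (R), we may assume that these relations hold at every flag. They survive further applications of (R) and (P), and they force every generic flag to have dimension at most $k$. We construct a bad sequence with a generic flag of smaller dimension.

\emph{Step 1: $\#E=o(R^k)$ along a subsequence.} If $k\geq d$, then $\#L\leq Ap^{n-1}$ gives $\#E\leq\rho R^d\leq\rho R^k$. Suppose that $k<d$, and put $m=n-d=\lfloor(n-1)/3\rfloor$. Then $k\leq n-m-1\leq2m+2$, so $\lfloor3(k-1)/2\rfloor\leq k-1+m$. Along a subsequence, Proposition~\ref{prop-count} gives
\[\#E\lesssim\rho\,R^dp^{k-d}\leq\rho R^k.\]

\emph{Step 2: one more equation.} By Step 1 and a count of coefficients, there is a nonzero $P\in\F_p[X_1,\ldots,X_k]$ of degree $o(R)$ vanishing on $E$. In particular, $\deg P<p$ for large $\nu$. Order multi-indices by degree and then lexicographically. For a point $y$, let $\alpha(y)$ be the first $\alpha$ with $\partial^\alpha P(y)\neq0$; it exists because $\deg P<p$. For a line $\ell$, let $\alpha(\ell)$ be the first $\alpha$ for which $\partial^\alpha P$ is not identically zero on $\ell$.

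Then $\alpha(y)=\alpha(\ell)$ for all but at most $\deg P$ points $y\in\ell$. By (R), we may assume that this holds at every flag. By (P), we may then assume that $\alpha(y)$ takes a single value $\alpha\neq0$ on each $E$. Choose $i$ with $\alpha_i>0$, and put $Q=\partial^{\alpha-e_i}P$. This gives $Q\in\cA$, depending only on $X_1,\ldots,X_k$, such that $Q=0$ and $\nabla Q\neq0$ at every flag.

\emph{Step 3: applying Lemma~\ref{lem-brush}.} Take a generic flag $(x,v)$ of the current sequence, and define
\[T=\{w\in K_1^n:w\cdot\nabla P(x)=0\text{ whenever }P\in\cA\text{ and }P(x)=0\}.\]
By \eqref{eq-variety} and Step 2, the gradients of $Q,G_{k+1},\ldots,G_n$ at $x$ are linearly independent. So $r:=\dim T\leq k-1$. Choose $r$ coordinates that form a coordinate system on $T$, and let $w^1,\ldots,w^r$ be the dual basis of $T$.

The rule $D_i(P(x))=w^i\cdot\nabla P(x)$ defines a derivation $D_i$ of $K_1$. By the symmetry of second derivatives,
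\[[D_i,D_j]\big(P(x)\big)=(D_iw^j-D_jw^i)\cdot\nabla P(x).\]
Thus $D_iw^j-D_jw^i$ lies in $T$. It vanishes in the $r$ chosen coordinates, so it is zero, and the $D_i$ commute. By Lemma~\ref{lem-flow}, $v$ lies in the $K'$-span of $T$. So on $K_1$, the derivation $D$ is a $K'$-linear combination of the $D_i$.

Let $K$ be the algebraic closure of $K_1$ in $K'$. The $D_i$ extend uniquely to $K$, and these two properties persist. Lemma~\ref{lem-brush} now provides a finite tuple $c=(c_j)$ in $K$ with
\[Dc=0\qquad\text{and}\qquad\trdeg\big(F(c,x)/F(c)\big)\leq k-1.\]

\emph{Step 4: lowering the dimension.} Write $c_j=f_j(x,v)/g(x,v)$ with $f_j,g\in\cA[X']$. After a reordering of coordinates, the following hold in $\K$. By (R), we may assume that they hold at every flag.
\begin{enumerate}[(i)]
\item $g\neq0$, and $g\,(v\cdot\nabla f_j)=f_j\,(v\cdot\nabla g)$ for all $j$.
\item Each $c_j$ is a root of a polynomial of bounded degree, with nonzero leading coefficient, whose coefficients are values at $x$ of fixed elements of $\cA$.
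\item For $i\geq k$, the coordinate $x_i$ is a root of a fixed polynomial with coefficients in $F[c,x_1,\ldots,x_{k-1}]$, whose leading coefficient is nonzero.
\end{enumerate}
Restrict $f_j(\cdot,v_\ell)/g(\cdot,v_\ell)$ to a line $\ell$. By (i), the numerator of its derivative has $R$ zeros, while its degree is $o(R)$. So the derivative is zero. A rational function of degree less than $p$ with zero derivative is constant. Hence, for large $\nu$, the value of $c$ at a flag depends only on the line.

Divide $L$ into classes according to this value. By (ii), each point lies in shadings from $O(1)$ classes. So (P) gives a bad sequence on which $c$ depends only on $\nu$. For a generic flag of this sequence, the entries of $c$ lie in $F$, and (iii) shows that the dimension is at most $k-1$. This contradicts the choice of $k$.
\end{proof}

\section{Sharpness}\label{sec-example}

The example is a product of copies of the quadric used by Tao~\cite{Tao}. A set $\Lambda\subseteq\F_q^N\times\F_q^N$ describes the lines $\{(t,a+tb):t\in\F_q\}$, $(a,b)\in\Lambda$, in $\F_q^{N+1}$. A $(u+1)$-plane containing one of these lines has the form $\{(t,y):y\in a_0+tb_0+U\}$ with $\dim U=u$. So the Wolff axioms with constant $A$ say exactly that
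\begin{equation}\label{eq-wolff}
\#\big(\Lambda\cap((a_0+U)\times(b_0+U))\big)\leq Aq^{\dim U}
\end{equation}
for all vectors $a_0,b_0$ and all subspaces $U$.

\begin{lemma}[Products]\label{lem-product}
If $\Lambda_1$ and $\Lambda_2$ satisfy \eqref{eq-wolff} with constants $A_1$ and $A_2$, then
\[\big\{((a_1,a_2),(b_1,b_2)):(a_1,b_1)\in\Lambda_1,\ (a_2,b_2)\in\Lambda_2\big\}\]
satisfies \eqref{eq-wolff} with constant $A_1A_2$.
\end{lemma}
\begin{proof}
Let $U_1$ and $U_2$ be the image and kernel of the projection of $U$ to the first factor. There are at most $A_1q^{\dim U_1}$ choices of $(a_1,b_1)$. Each choice confines $a_2$ and $b_2$ to cosets of $U_2$, which leaves at most $A_2q^{\dim U_2}$ choices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(b)]
Let $\Lambda_1$ consist of the $q^3$ pairs
\[a=(\alpha,\gamma,-\alpha^2),\qquad b=(\beta,\beta^2,\gamma-2\alpha\beta),\qquad\alpha,\beta,\gamma\in\F_q.\]
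The corresponding lines lie on the quadric $y_3=ty_2-y_1^2$, which has $q^2$ points for each $t$. We check \eqref{eq-wolff} with $A=4$. The cases $\dim U=0$ and $\dim U=3$ are trivial. If $\dim U=2$, then $(\alpha,\gamma)$ satisfies a nontrivial equation of degree at most $2$, so there are at most $2q^2$ pairs.

Suppose that $U$ is spanned by a vector $w\neq0$. If $w_1=0$, then $\alpha$ and $\beta$ are determined, so there are at most $q$ pairs. If $w_1\neq0$, then $\alpha$ and $\beta$ each satisfy a monic quadratic equation, and $\alpha$ determines $\gamma$. So there are at most $4$ pairs.

The set $\Lambda_0=\F_q\times\{0\}$ satisfies \eqref{eq-wolff} with $N=1$ and $A=1$. Let $m=n-d=\lfloor(n-1)/3\rfloor$, and take the product of $m$ copies of $\Lambda_1$ and $n-1-3m$ copies of $\Lambda_0$. By Lemma~\ref{lem-product}, this gives $q^{n-1}$ lines in $\F_q^n$ obeying the Wolff axioms with constant $4^m$. They cover at most $q\cdot q^{2m}\cdot q^{n-1-3m}=q^d$ points.
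\end{proof}

\end{document}
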